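\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[noend]{algorithmic}
\usepackage[ruled]{algorithm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\M}{\mathbb{M}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\kb}{\overline{k}}
\newcommand{\ratto}{\dashrightarrow}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Pic}{Pic}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
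\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Parametrization of Surfaces in Polynomial Time]{Rational Parametrization of Surfaces\\ in Polynomial Time\\ -- The Jung Method in Closed Form --}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the geometric part of the parametrization problem for algebraic surfaces has polynomial bit complexity. Given a surface in $\P^3$ over a number field, of any degree and with any singularities, a deterministic polynomial time algorithm either finds that it is not rational or maps it birationally to a del Pezzo surface of degree at least five. Hence a rational surface can be parametrized in polynomial time over an extension of degree at most six, and over the ground field once a smooth rational point is known. Rationality of surfaces is in $\mathrm{NP}\cap\mathrm{coNP}$, every rational surface has a parametrization of polynomial bit size, and the L\"uroth problem in two variables is solvable in polynomial time. We also parametrize over the algebraic closure in polynomial time, although this may require a field of exponential degree. The main tool is a closed formula which replaces the blow ups in Jung's method.
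\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A rational variety can be described by equations or by a parametrization. Passing from the first description to the second is a basic task of constructive algebraic geometry. For plane curves its cost is understood. Singularities can be analyzed in polynomial time \cite{Ch86,Ko94}, adjoints transform a curve of genus zero into a conic \cite{HH90}, and the only arithmetic left is to find a point on that conic.

For surfaces the underlying theory is due to Castelnuovo, Enriques, Manin and Iskovskikh. Schicho \cite{Sc98} turned it into an algorithm, in which adjoint linear systems reduce the surface to a conic bundle or a del Pezzo surface. Over non-closed fields these base cases were treated in \cite{Sc00,GHPS06,HS06,GPS09,GHPS10}. Schicho also proved a polynomial bound for the \emph{degree} of a parametrization \cite{Sc99,Sc06}. Adjoints are defined on a desingularization, and the bounds of \cite{BGMW} for general desingularization are far from polynomial. Beck \cite{Be08} returned to the method of Jung \cite{Ju08} in order to obtain adjoints at a reasonable cost (see also \cite{BS08}). He named the efficient parametrization of surfaces in $\P^3_\Q$, with or without field extensions, as the final goal. We know of no published polynomial bound for the running time of a parametrization algorithm for surfaces, or for the bit size of its output. The difficulty is that blow ups, contractions and elementary transformations are iterated. The number of steps grows with the degree, and each step may multiply the size of the data.

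The purpose of this paper is to replace all these iterations by a bounded number of polynomial time steps. What remains is, as for curves, to find one point on a variety of bounded degree. The results are stated in Section~\ref{sec.Problem}. In Section~\ref{sec.Jung} we write down a model with rational singularities from the derivatives of the discriminant, and we compute adjoint spaces by linear algebra. Section~\ref{sec.Adj} reduces the surface to bounded degree, and Section~\ref{sec.Param} produces the parametrizations. Section~\ref{sec.Concl} contains an application and an open problem. The less standard results that we quote are stated in an appendix. The exponents of our algorithms are large, and we make no claim about practical performance.

We fix some notions first. The ground field $k$ is a number field. It is part of the input and is given by the minimal polynomial of a generator. Polynomials are written densely, with integers in binary, and \emph{size} means bit length. Algorithms are deterministic unless stated otherwise. Throughout, $X\subset\P^3_k$ is a geometrically integral surface given by its equation, and $\LL:=k(X)$. We use freely the Hodge index, vanishing, cone and base point free theorems for surfaces \cite{KM98}.

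\section{The Parametrization Problem}\label{sec.Problem}

\begin{dfn}[Parametrizations]
A \emph{parametrization} of $X$ over a field $k'\supseteq k$ is a birational map $\P^2_{k'}\ratto X_{k'}$. We call $X$ \emph{rational} if it has a parametrization over $k$, and \emph{geometrically rational} if it has one over $\kb$.
\end{dfn}

In the next two theorems all birational maps are computed together with their inverses. Del Pezzo surfaces are smooth, and those of degree at least five are anticanonically embedded.

\begin{thm}[Reduction to Del Pezzo Surfaces]\label{thm.Reduction}
There is a polynomial time algorithm which decides whether $X$ is geometrically rational, and then
\begin{itemize}
\item either reports correctly that $X$ is not rational,
\item or computes a birational map over $k$ from $X$ to a del Pezzo surface $Z$ of degree at least $5$, and a parametrization of $X$ over an extension of $k$ of degree at most $6$.
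\end{itemize}
In the second case $X$ is rational if and only if $Z(k)\neq\emptyset$.
\end{thm}

\begin{thm}[Parametrization over the Ground Field]\label{thm.Ground}\mbox{}
\begin{enumerate}
\item Given $X$ and a smooth point in $X(k)$, one can decide in polynomial time whether $X$ is rational, and compute a parametrization over $k$ if it is.
\item Without a given point, rationality of $X$ is in $\mathrm{NP}\cap\mathrm{coNP}$. It can be decided in Las Vegas polynomial time with an oracle for factoring integers.
\item If $X$ is rational, it has a parametrization over $k$ of polynomial size. Under the generalized Riemann hypothesis (GRH) one can be found in quantum polynomial time.
\item If $k=\Q$, $X$ is rational and the surface $Z$ of Theorem~\ref{thm.Reduction} has degree different from $6$, then a parametrization over $\Q$ can be found in Las Vegas polynomial time with an oracle for factoring integers.
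\end{enumerate}
\end{thm}

\begin{rem}[The Arithmetic Cannot Be Avoided]\label{rem.Hard}
A parametrization of the cone over a conic yields a point on the conic. Over $\Q$, finding such points is as hard as factoring squarefree integers (by a randomized reduction, assuming GRH \cite{Ro87}). Similarly, let $L$ be a cubic field and $a\in\Q^*$ a norm from $L$. The affine cubic surface $N_{L/\Q}(\xi)=a$ is isomorphic to a two-dimensional torus, hence rational, and a parametrization solves the norm equation. So removing the exception in (4) would reduce all cubic norm equations over $\Q$ to factoring.
\end{rem}

Over $\kb$ one cannot afford to write down a common field for all coefficients. We fix an embedding $k\subset\C$ and represent each algebraic number on its own, by its minimal polynomial over $\Q$ and an isolating disc.

\begin{thm}[Parametrization over the Algebraic Closure]\label{thm.Closure}
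If $X$ is geometrically rational, one can compute in polynomial time a straight line program, with algebraic numbers as constants, for a parametrization over $\kb$. On the other hand, for every $d\ge3$ there is a geometrically rational surface over $\Q$, of degree $d$ and of size polynomial in $d$, which has no parametrization over a number field of degree less than $2^{d-3}$.
\end{thm}

\begin{rem}[Basic Operations]\label{rem.Basic}
The following take polynomial time over number fields when the number of variables is bounded \cite{Le87,Ch84}:
\begin{enumerate}
\item linear algebra over $k$ and over rational function fields, greatest common divisors, and sums and products of lists of polynomials;
\item factorization of polynomials, adjunction of a root, and solution of zero-dimensional systems;
\item given $x,y,z\in\LL$ with $x,y$ algebraically independent, finding the minimal polynomial of $z$ over $k(x,y)$ and, if $\LL=k(x,y,z)$, rewriting elements of $\LL$ in terms of $x,y,z$.
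\end{enumerate}
In (3) B\'ezout's theorem bounds the degrees, so that the task is linear algebra. We compose polynomial time procedures only a bounded number of times. The two exceptions, in Lemmas~\ref{lem.Integral} and~\ref{lem.Section}, are estimated separately.
\end{rem}

\section{The Method of Jung in Closed Form}\label{sec.Jung}

In this section we compute the adjoint spaces of a smooth model of $X$ without constructing that model.

\subsection{Models as Ramified Coverings of the Plane}

A \emph{linear system} is a finite-dimensional $k$-subspace $V\subset\LL$, given by a basis. It is \emph{big} if the image of the associated rational map is a surface, and \emph{birational} if the map is birational onto its image. For big $V$ let $Y_V$ be the normalization of the image in $\LL$, and let $H_V$ be the pullback of a hyperplane. Then $Y_V$ is a normal projective model of $X$, and $H_V$ is ample and free. As in \cite{Be08} we describe such a model as a covering of the plane.

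\begin{dfn}[Presentations]
A \emph{presentation} of $Y_V$ consists of generators $x,y,z$ of $\LL$ and an integer $w\ge1$ with the following properties. The map $(1:x:y)$ is given by three elements of $V$ without common zero on $Y_V$. The minimal polynomial $f=z^n+f_1z^{n-1}+\dots+f_n$ of $z$ over $k(x,y)$ has coefficients $f_i\in k[x,y]$ of degree at most $iw$. The degree of $\disc_z f$ in $y$ is $wn(n-1)$.
\end{dfn}

Then $Y_V$ is the normalization of $\P^2$ in $\LL$, and $H_V$ is the pullback of a line.

\begin{lem}[Noether Normalization]\label{lem.Noether}
Given a big linear system $V$, a presentation of $Y_V$ can be computed in polynomial time. If $V$ is birational, so can a birational map from $X$ to a surface in $\P^3$ of degree at most $H_V^2$.
\end{lem}
\begin{proof}
Let $v_0,\dots,v_s$ be the basis and put $v(c):=\sum c^iv_i$. If the $v_i$ are proportional to forms of degree $d_0$ on $X$, then $H_V^2\le d:=d_0^2\deg X$. At each point of the image surface, $v(c)$ vanishes for at most $s$ values of $c$. The curve $v(0)=0$ on the image has at most $d$ components. So there is $c_1\in\{0,\dots,sd\}$ for which $v(0)=v(c_1)=0$ consists of at most $d$ points, and then $c_2\in\{0,\dots,sd\}$ for which $v(0),v(c_1),v(c_2)$ have no common zero.

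Such a triple is recognized by the degree of the map to $\P^2$. On a desingularization where the map is a morphism, write the pullback of $H_V$ as $H=M+E$, with moving part $M$ and fixed part $E$. Then $H^2-M^2=H\cdot E+M\cdot E$, and both terms are non-negative. If $H\cdot E=0$ and $E\ne0$, then $M\cdot E=-E^2>0$. So the degree $M^2$ attains its maximum $H_V^2$ exactly for the triples without common zero. To compute the degree of a dominant map $(1:x:y)$, let $g_0,\dots,g_l$ generate $\LL$. One of the elements $\sum c^ig_i$ with $0\le c\le ld^2$ is primitive over $k(x,y)$, and we take one of largest degree.

This gives $x,y$ and a primitive element $z$. Multiply $z$ by a polynomial to make it integral, and choose $w$. The discriminant of the weighted homogenization of $f$ is a form of degree $wn(n-1)$. After a projective change of coordinates with small integer entries it does not vanish at $(0:0:1)$, as required. If $V$ is birational we may take $g_i=v_i/v_0$. Then four elements of $V$ define the map to $\P^3$.
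\end{proof}

\subsection{Adjoint Spaces of a Normal Surface}

Fix a presentation of $Y=Y_V$. Let $\Delta$ be the squarefree part of $y(y-1)\disc_zf$. We scale it to be monic in $y$. Its degree $\delta\ge2$ in $y$ is also its total degree. Let $R$ be the localization of $k(x)[y]$ at the polynomials prime to $\Delta$, and let $O$ be the integral closure of $R$ in $\LL$. The maximal ideals of $O$ correspond to the prime divisors $\Gamma\subset Y$ above the curve $\Delta=0$. For $N:=wn^2$ we have $\Delta^NO\subseteq R[z]$. Put
\[
\theta:=\frac{\Delta}{\partial_y\Delta}\,\partial_y\qquad\text{and}\qquad P(T):=\prod_\alpha(T-\alpha),
\]
where $\alpha$ runs over the rational numbers in $[0,N)$ with denominator at most $n$.

\begin{lem}[Integrality Is a Linear Condition]\label{lem.Integral}
An element $g\in\LL$ lies in $O$ if and only if $P(\theta)g\in R[z]$. Hence, given a finite-dimensional subspace $U\subset\LL$ over $k$ or over $k(x)$ and elements $c_1,\dots,c_l\in\LL$, the subspace $\{g\in U\mid gc_i\in O\text{ for all }i\}$ can be computed in polynomial time.
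\end{lem}
\begin{proof}
Let $e_\Gamma\le n$ be the ramification index of $\Gamma$. Completion at $\Gamma$ embeds $\LL$ into the field of Laurent series in $\Delta^{1/e_\Gamma}$ over $\overline{k(x)}$. There $\theta$ acts as $\Delta\,d/d\Delta$, because both derivations are $k(x)$-linear and fix $\Delta$. So $P(\theta)$ multiplies the term with exponent $\alpha$ by $P(\alpha)$. If $g\in O$, all terms with exponent below $N$ disappear, and $P(\theta)g\in\Delta^NO\subseteq R[z]$. If $g$ has a pole along some $\Gamma$, so has $P(\theta)g$.

On coordinate vectors in the basis $1,\dots,z^{n-1}$, the derivation $\theta$ acts as $v\mapsto h^{-1}(a\,\partial_yv+Bv)$, with polynomials $a,h$ and a polynomial matrix $B$. We may assume that the vector of $g$ is $v_0/h$ with $v_0$ polynomial. After $i$ factors $\theta-\alpha$ it is $v_i/h^{2i+1}$. Here $v_{i+1}$ is a combination of $v_i$ and $\partial_yv_i$ whose coefficients have uniformly polynomial size. So degree and coefficient length grow additively, by a polynomial amount in each of the at most $Nn^2$ steps. Finally, membership in $R[z]$ means that the numerators are divisible by a known power of $\Delta$. This is a system of linear equations.
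\end{proof}

\begin{lem}[Adjoint Spaces]\label{lem.Adjoint}
Let $H:=H_V$. For $j,m\ge0$ the space $H^0(Y,jH+mK_Y)$ can be computed in time polynomial in $j$, $m$ and the size of the presentation.
\end{lem}
\begin{proof}
Let $J\subset O$ be the intersection of the maximal ideals. We first compute generators of $J^{-1}$. Let $U$ be the $k(x)$-span of the elements $\Delta^{-N-1}y^az^i$ with $0\le a\le(N+1)\delta$ and $0\le i<n$. It contains the $z^i$, and $U+R[z]=\Delta^{-N-1}R[z]$. So every $R$-module between $R[z]$ and $\Delta^{-N-1}R[z]$ is generated by its intersection with $U$. This applies to $O$ and to $J^{-1}$.

Lemma~\ref{lem.Integral} gives generators $b_i$ of $O$. The series expansions show that $\theta O\subseteq J$, and that $\ord_\Gamma\theta b=1$ whenever $\ord_\Gamma b=1$. Since $\theta R\subseteq\Delta R$, the ideal $J$ is generated by $\Delta$ and the $\theta b_i$. A second use of Lemma~\ref{lem.Integral} gives generators $c_i$ of $J^{-1}$. Then $\min_i\ord_\Gamma c_i=-1$ for every $\Gamma$.

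Take $K_Y$ to be the divisor of $dx\wedge dy$, and $H$ the pullback of the line at infinity. Along $\Gamma$ the condition on a section $g$ is $\ord_\Gamma g+m(e_\Gamma-1)\ge0$, that is, $\ord_\Gamma(g\Delta^m)\ge m$. So the conditions above $\Delta=0$ say that
\begin{equation}\label{eqn.Cond}
g\,\Delta^mc_i^m\in O\quad\text{for all }i.
\end{equation}
They imply $g\Delta^{m+N}\in R[z]$. Over the generic point of any other curve in $\P^2$ the covering is \'etale. An integral basis there is given by the powers of $z$, or of $z/y^w$ for the line at infinity. So the remaining conditions say that
\[
g=\Delta^{-m-N}\sum_{i<n}g_iz^i,\qquad g_i\in k[x,y],\qquad \deg g_i\le j-3m+(m+N)\delta-iw.
\]
We impose \eqref{eqn.Cond} on this $k$-space by a third use of Lemma~\ref{lem.Integral}.
\end{proof}

\subsection{Simplifying the Singularities}

Jung's method begins with an embedded desingularization of the curve $\Delta=0$. Bogomolov and Pantev \cite{BP96} and Paranjape \cite{Pa99} showed that stable pointed rational curves can serve this purpose. We add two observations. The stable model is controlled by the derivatives of $\Delta$, and for surfaces it is enough to dominate it. Put
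\[
\sigma_i:=\frac{\partial_y^i\Delta}{i!\,\Delta}\ne0\qquad(1\le i\le\delta).
\]

\begin{thm}[A Closed Formula]\label{thm.Jung}
Let $\varphi_1,\dots,\varphi_s$ be the functions $x$, $y$ and $\sigma_j^i/\sigma_i^j$ for $1\le i<j\le\delta$. Let $V_1$ be spanned by the coefficients of the polynomial
\[
\prod_{l=1}^s(1+\varphi_lT)\in\LL[T].
\]
Then $V_1$ is big, and $Y_{V_1}$ has only rational singularities.
\end{thm}
\begin{proof}
We use the following consequence of Zariski's main theorem. If a rational map from a normal variety becomes a morphism after composition with a finite morphism, then it is a morphism. The coefficients of the product define a finite morphism $(\P^1)^s\to\P^s$. So $V_1$ is big, and each $\varphi_l$ is a morphism $Y_{V_1}\to\P^1$. For the rest of the proof we extend the ground field to $\C$.

Let $B$ be the smooth projective curve whose function field is the splitting field of $\Delta=\prod_a(y-y_a)$ over $\C(x)$. Let $\cC\to B$ be the stable model of the pointed line $(\P^1;y_1,\dots,y_\delta,\infty)$, and put $u_a:=1/(y-y_a)$. By Theorem~\ref{thm.Stable} the forms $u_a\,dy$ define a finite morphism
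\[
\cC\to B\times\P^{\delta-1},
\]
with second component $(u_1:\dots:u_\delta)$. By Taylor's formula, $\sigma_i$ is the $i$-th elementary symmetric function of the $u_a$.

Let $\M$ be a compositum of $\C(X)$ and $\C(B)(y)$ over $\C(x,y)$. Let $\cC'$ and $Y'$ be the normalizations of $\cC$ and $Y_{V_1}$ in $\M$. The covering $\cC'\to\cC$ is \'etale outside the marked sections and finitely many fibers, among which we include the singular ones. This boundary has normal crossings away from the nodes of the fibers. At a node $\cC$ has a local equation $uv=t^e$ with boundary $t=0$, so it is a cyclic quotient of $\C^2$ with its coordinate axes. In both cases Jung's theorem \cite{Ju08} shows that the germs of $\cC'$ are quotients of smooth germs by finite abelian groups. So $\cC'$ has rational singularities.

We claim that $(u_1:\dots:u_\delta)$ is a morphism on $Y'$. Let $p\in Y'$. By normality, $\sigma_j^i/\sigma_i^j$ is regular at $p$ if and only if $\sigma_j^{\delta!/j}/\sigma_i^{\delta!/i}$ is. So this relation between $i$ and $j$ is transitive. Any two indices are comparable, because the $\varphi_l$ are morphisms. Hence there is an index $i$ such that $\sigma_j^i/\sigma_i^j\in\OO_{Y',p}$ for all $j$.

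Choose $\rho$ in an algebraic closure of $\M$ with $\rho^i=\sigma_i$. The elementary symmetric functions of the $u_a/\rho$ are the $\sigma_j/\rho^j$. These are integral over $\OO_{Y',p}$, and the $i$-th one equals $1$. So the $u_a/\rho$ are integral, and no maximal ideal of the integral closure contains them all. Therefore the elements $u_a^i/\sigma_i$ of $\M$ lie in $\OO_{Y',p}$, and one of them, say for $a=b$, is a unit. Then all $(u_a/u_b)^i$, and so all $u_a/u_b$, are regular at $p$. This proves the claim.

The map $Y'\ratto B$ is a morphism because $x$ is. Hence $Y'\ratto\cC$ is a morphism, and it lifts to a proper birational morphism $Y'\to\cC'$. By Theorem~\ref{thm.RatSing}, first $Y'$ and then $Y_{V_1}$ have rational singularities.
\end{proof}

\begin{ex}
Apply the formula to the cusp $\Delta=y^2-x^3$. The only function besides $x$ and $y$ is $\sigma_2/\sigma_1^2=(1-x^3/y^2)/4$. Near the origin, making it a morphism amounts to the blow up with weights $(2,3)$.
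\end{ex}

There are fewer than $\delta^2+2$ factors, each of polynomial size. So $V_1$ can be computed in polynomial time. One more step leaves only singularities which impose no adjoint conditions.

\begin{lem}[A Model with Du Val Singularities]\label{lem.DuVal}
Put $Y_1:=Y_{V_1}$ and $H_1:=H_{V_1}$, and let $\pi:S\to Y_1$ be the minimal desingularization. Then $V_2:=H^0(Y_1,4H_1+K_{Y_1})$ is big, and $S\to Y_{V_2}$ is a morphism which contracts only $(-2)$-curves.
\end{lem}
\begin{proof}
By Theorem~\ref{thm.RatSing} and vanishing on $S$, the sheaves $\omega_{Y_1}(jH_1)$ have no higher cohomology for $j\ge1$. So $\omega_{Y_1}(3H_1)$ is globally generated by Castelnuovo--Mumford regularity. Since $K_S$ is $\pi$-nef, the map $\pi^*\omega_{Y_1}=\pi^*\pi_*\omega_S\to\omega_S$ is onto. Hence $3\pi^*H_1+K_S$ is free. So $4\pi^*H_1+K_S$ is free and big, and its space of sections is $V_2$. A curve on which it has degree zero has degree zero for both $\pi^*H_1$ and $K_S$.
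\end{proof}

From now on $S$ is this smooth model of $X$, $K:=K_S$, and $H$ is the pullback of $H_{V_2}$. It is nef and big. We write
\[
A(j,m):=H^0(S,jH+mK).
\]

\begin{cor}[Adjoints in Polynomial Time]\label{cor.Adjoints}
For $j,m\ge0$ the linear system $A(j,m)$ can be computed in time polynomial in $j$, $m$ and the size of $X$. In polynomial time one can compute $\chi(\OO_S)$, $H^2$ and $H\cdot K$, and decide whether $X$ is geometrically rational.
\end{cor}
\begin{proof}
By Lemma~\ref{lem.DuVal}, $K$ is the pullback of the canonical divisor of $Y_{V_2}$. So Lemmas~\ref{lem.Noether} and~\ref{lem.Adjoint} compute $A(j,m)$. The three numbers follow from $\dim A(j,1)=\chi(\OO_S)+(j^2H^2+jH\cdot K)/2$ for $j=1,2,3$. By Castelnuovo's criterion, $X$ is geometrically rational if and only if $A(0,2)=0$ and $\chi(\OO_S)=1$.
\end{proof}

\section{Reduction to Bounded Degree}\label{sec.Adj}

In this section $X$ is geometrically rational.

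\subsection{The Last Adjoint System}

We read off the end of the adjunction process from two of the spaces $A(j,m)$. The contractions occur only in the proof. This use of adjoints is Schicho's, as are the \emph{level} $\lambda$ and a polynomial bound for it \cite{Sc98,Sc99,Sc06}. We prove the version that we need.

\begin{lem}[The Level]\label{lem.Level}
Put $M:=H^2+(H\cdot K)^2$. There are $\lambda\in\frac16\Z$ with $0<\lambda\le3M$ and a birational morphism from $S_{\kb}$ to a smooth surface $S'$, such that the images $H',K'$ of $H,K$ satisfy:
\begin{enumerate}
\item $A(j,m)\otimes\kb=H^0(S',jH'+mK')$ whenever $j\ge0$ and $m\ge j(\lambda-\frac16)$.
\item For $D:=6(H'+\lambda K')$ the divisor $D-K'$ is nef and big.
\item Either $D\sim0$, or $D\sim\nu\Phi$ with $\nu\ge1$, where $\Phi\cong\P^1$ is a general fiber of a morphism $S'\to\P^1$.
\end{enumerate}
In particular $6\lambda$ is the largest $m$ with $A(6,m)\ne0$.
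\end{lem}
\begin{proof}
We construct contractions $S_{\kb}=S_0\to S_1\to\cdots$ and integers $0=t_0\le t_1\le\cdots$ such that $D_i(t):=H_i+tK_i$ is nef and big for $t=t_i$. Here $H_i,K_i$ are the images of $H,K$. Since $K_i$ is not nef, there is a largest $t\ge t_i$ with $D_i(t)$ nef.

Suppose that $D_i(t)$ is big, and write it as ample plus effective. For small $\epsilon>0$, the divisor $D_i(t+\epsilon)$ can be negative only on components of the effective part. So one such component $\Gamma$ has $D_i(t)\cdot\Gamma=0>K_i\cdot\Gamma$. By the index theorem it is a $(-1)$-curve, and $t=H_i\cdot\Gamma$ is an integer. Contract $\Gamma$ and put $t_{i+1}:=t$. Then $jH_i+mK_i$ is the pullback of $jH_{i+1}+mK_{i+1}$ plus $(m-jt_{i+1})\Gamma$.

The process ends on a surface $S'=S_l$ with a value $t=\lambda>t_l$ for which $D_l(\lambda)$ is nef of square zero. If $D_l(\lambda)$ is not numerically trivial, then $D_l(\lambda)\cdot H'>0$ because $H'$ is nef and big. Hence $D_l(\lambda)\cdot K'<0$. So a decomposition of $D_l(\lambda)$ according to the cone theorem involves a $K'$-negative extremal curve $\Gamma$, and $D_l(\lambda)^2=0$ forces $D_l(\lambda)\cdot\Gamma=0$. If $D_l(\lambda)$ is numerically trivial, any $K'$-negative extremal curve has this property. As $-K'\cdot\Gamma\in\{1,2,3\}$, we get $6\lambda\in\Z$ and $t_l\le\lambda-\frac16$. This gives (1). It also gives (2), since $D_l(t)$ is nef and big for $t_l\le t<\lambda$.

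By the base point free theorem, $D$ is the pullback of an ample divisor under a contraction to a point or to a curve. The curve is $\P^1$ because $S'$ is rational, and the fibers are rational because $D\cdot K'<0$. This is (3). For $i>0$ the divisor $D+iK'$ is negative on the nef class $H'$ in the first case and on $\Phi$ in the second. This gives the last assertion.

It remains to bound $\lambda$. Put $t_{l+1}:=\lambda$ and $v(t):=D_i(t)^2$ on $[t_i,t_{i+1}]$. This function is continuously differentiable and takes integer values at integers. We have $v''=2K_i^2$, which increases with $i$. Let $t^*$ be the first $t_i$ with $K_i^2\ge0$, or $\lambda$ if there is none. On $[0,t^*]$ we have $v''\le-2$, so
\[
0\le v(t^*)\le M-(t^*-H\cdot K)^2 .
\]
Hence $v(t^*)\le M$ and $t^*\le2M$. If $K_i^2\ge0$, then $-K_i$ is effective by Riemann--Roch, and the index theorem gives $v'=2D_i(t)\cdot K_i<0$ for $t<\lambda$. So $v$ is positive and strictly decreasing on $[t^*,\lambda)$. This interval therefore contains at most $M$ integers, and $\lambda\le3M$.
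\end{proof}

Write $\mu:=6\lambda$. The two cases in (3) are distinguished by $\dim A(6,\mu)$. If this dimension is $1$, then $-K'$ is nef and big, and $A(18,3\mu-3)\otimes\kb=H^0(S',-3K')$. This linear system is birational, of degree $9K'^2\le81$. So only the other case needs more work.

\subsection{Conic Bundles}

\begin{lem}[Equation of the Generic Fiber]\label{lem.Conic}
Suppose that $\dim A(6,\mu)>1$. In polynomial time one can compute a smooth conic $C\subset\P^2_k$, elements $a_1,a_2,a_3\ne0$ of $\E:=k(C)$, and an isomorphism of $\LL$ with the function field of the conic
\[
q:=a_1x_1^2+a_2x_2^2+a_3x_3^2=0\quad\text{over }\E.
\]
\end{lem}
\begin{proof}
Put $U:=A(6,\mu)$. Over $\kb$ we have $U=u_0\cdot\kb[t]_{\le\nu}$, where $t$ is a coordinate on the base of the fibration. Let $\E\subset\LL$ be generated by the ratios of elements of $U$, and let $\partial$ be one of $\partial_x,\partial_y$ that does not vanish on $\E$. Compute
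\[
\{g\in\LL\mid g\,(u\,\partial u'-u'\,\partial u)\in U\cdot U\text{ for all }u,u'\in U\}.
\]
This is an intersection of finite-dimensional spaces. Over $\kb$ the elements $u\,\partial u'-u'\,\partial u$ span $u_0^2(\partial t)\,\kb[t]_{\le2\nu-2}$, so the result is $(\partial t)^{-1}\kb[t]_{\le2}$. A basis $\xi_0,\xi_1,\xi_2$ of it identifies $\E$ with the function field of a conic $C$.

Next, $W:=A(18,3\mu-1)$ is the space of sections of $3\nu\Phi-K'$. The divisor
\[
(3\nu-1)\Phi-2K'=2(D-K')+(\nu-1)\Phi
\]
is nef and big. By vanishing, $W$ restricts onto $H^0(\Phi,-K_\Phi)$. So any three elements $g_1,g_2,g_3\in W$ that are linearly independent over $\E$ embed the generic fiber as a smooth conic. We find them in a basis of $W$ by testing Wronskians for a non-zero derivation of $\LL$ over $\E$. Its field of constants is $\E$, since $\E$ is algebraically closed in $\LL$.

The image of $X$ in $C\times\P^2$ is a divisor of some class $\cN\boxtimes\OO(2)$. Here $\deg\cN$ is the degree of the map $(g_1:g_2:g_3)$, which is at most $(3\nu\Phi-K')^2\le12\nu+9$. So there is a quadratic relation between the $g_i$ whose coefficients are forms of degree $12\nu+9$ on $C$. We find it by linear algebra and diagonalize it.
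\end{proof}

Degenerate fibers are usually removed one after the other, as in \cite{Sc00}. We remove them all at once, and without a point on $C$.

Let $P\in C$ be a closed point, with completed local ring $O_P=k(P)[[\pi]]$. Two of the orders $\ord_Pa_i$ have the same parity. So after renumbering and a substitution $x_i=\pi^{n_i}y_i$,
\begin{equation}\label{eqn.Local}
q=\pi^{\ell}\,(u_1y_1^2+u_2y_2^2+\pi^{\varepsilon}u_3y_3^2)
\end{equation}
with units $u_i$ and $\varepsilon\in\{0,1\}$. If all $a_i$ are units we take $n_i=\ell=0$. Call $P$ \emph{essential} if $\varepsilon=1$ and the residue of $-u_2/u_1$ is not a square in $k(P)$. Let $r$ be the sum of the degrees of the essential points. It can be computed in polynomial time, by factoring over each field $k(P)$ separately.

\begin{lem}[Few Essential Points]\label{lem.Minimal}
If $r\ge4$, then $X$ is not rational. If $r\le3$, one can compute in polynomial time a birational linear system $V$ with $H_V^2\le17$.
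\end{lem}
\begin{proof}
If $\varepsilon=0$ or $P$ is essential, put $\Lambda_P:=\{y\in O_P^3\}$ and $\ell_P:=\ell$. Otherwise choose $s\in k(P)$ with $s^2\equiv-u_2/u_1$, and put
\[
\Lambda_P:=\{y\in O_P^3\mid y_1\equiv sy_2\bmod\pi\},\qquad\ell_P:=\ell+1.
\]
In all cases $\pi^{-\ell_P}q$ is integral on $\Lambda_P$. Its discriminant has order $1$ if $P$ is essential and order $0$ otherwise (in the last case the order is $1+2-3$). The lattices $\Lambda_P$ and $\pi^{\ell_P}O_P$ define a vector bundle $\cE$ with generic fiber $\E^3$ and a line bundle $\cL$ on $C$, and $q$ is a quadratic form on $\cE$ with values in $\cL$.

The isotropic lines of $q$ form a smooth conic bundle over $C$ which is birational to $X$. Its degenerate fibers lie over the essential points and are irreducible over $k(P)$. So its Picard rank is $2$ and its canonical class has square $8-r$. For $r\ge4$ it is not rational by Theorem~\ref{thm.Isk}.

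Let $r\le3$. Over $\kb$ the bundle $\cE$ is a sum of line bundles of degrees $d_1\ge d_2\ge d_3$. Put $\gamma_i:=\deg\cL-2d_i$. The discriminant gives $\gamma_1+\gamma_2+\gamma_3=r$. Write $\cE(j):=\cE\otimes\OO_C(j)$, where $\OO_C(1)$ has degree $2$.

The $n_i$ and the total degree of the points with $\Lambda_P$ non-trivial are polynomially bounded. Hence so are the $|d_i|$. Moreover, $H^0(C,\cE(j))$ can be computed in polynomial time for polynomially bounded $|j|$. Indeed, the coordinates of its sections are quotients of forms on $C$ with a known common denominator. The lattices impose linear conditions on the numerators, which are read from power series expansions of polynomial order over the fields $k(P)$.

Let $j_0$ be least with $H^0(C,\cE(j_0))\ne0$, so that $d_1+2j_0\in\{0,1\}$. Choose a section $v\ne0$. If $q(v)=0$, projection from $v$ gives a function $\eta$ with $\LL=\E(\eta)$. Then the $\xi_i$ and $\xi_i\eta$ span a birational system of degree $4$.

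If $q(v)\ne0$, then $\deg\cL+4j_0\ge0$. Hence $\gamma_2\ge\gamma_1\ge-2$, and so $\gamma_3\le7$. Let $j_1$ be least such that $H^0(C,\cE(j_1))$ spans the generic fiber. Then $d_3+2j_1\in\{0,1\}$. Choose a basis of the generic fiber among these sections. In this basis the coefficients of $q$ are sections of $\cL(2j_1)$, whose degree is
\[
\gamma_3+2(d_3+2j_1)\le9.
\]
So $X$ is birational to a component of a divisor of bidegree $(e,2)$ in $C\times\P^2$ with $e\le9$. Its degree under the Segre embedding is at most $e+8\le17$.
\end{proof}

\subsection{The Algorithm}

The preceding results show that the following algorithm is correct. It consists of a bounded number of steps, each of which takes polynomial time.

\begin{algorithm}[H]
\caption{$\texttt{Reduce}(X)$}\label{alg.Reduce}
\begin{algorithmic}[1]
\REQUIRE A geometrically integral surface $X\subset\P^3_k$.
\ENSURE A negative answer, or a birational map to a geometrically rational surface of degree at most $81$ in $\P^3_k$.
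\STATE Compute a presentation of the normalization of $X$, and $\Delta$;
\STATE Compute $V_1$ (Theorem~\ref{thm.Jung}) and a presentation of $Y_{V_1}$;
\STATE Compute $V_2$ (Lemma~\ref{lem.DuVal}) and a presentation of $Y_{V_2}$;
\IF{$\chi(\OO_S)\ne1$ or $A(0,2)\ne0$}
\STATE \textbf{return} ``not geometrically rational'';
\ENDIF
\STATE $M:=H^2+(H\cdot K)^2$; $\mu:=\max\{m\le18M\mid A(6,m)\ne0\}$;
\IF{$\dim A(6,\mu)=1$}
\STATE $V:=A(18,3\mu-3)$;
\ELSE
\STATE Compute $C$, $q$ (Lemma~\ref{lem.Conic}) and $r$;
\IF{$r\ge4$}
\STATE \textbf{return} ``geometrically rational, but not rational'';
\ENDIF
\STATE Compute $V$ as in Lemma~\ref{lem.Minimal};
\ENDIF
\STATE \textbf{return} the map to $\P^3$ obtained from $V$ by Lemma~\ref{lem.Noether};
\end{algorithmic}
\end{algorithm}

\section{Computing Parametrizations}\label{sec.Param}

\subsection{Surfaces of Bounded Degree}

In bounded degree the work can be done by finitely many formulas which do not depend on the input. We prove that they exist. An implementation would use the methods of \cite{GHPS06,HS06,GPS09,GHPS10} instead.

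\begin{lem}[Universal Formulas]\label{lem.Bounded}
Let $X$ be geometrically rational of degree at most $81$. In polynomial time one can compute a parametrization over an extension of $k$ of bounded degree. Also in polynomial time, one can either find that $X$ is not rational, or compute
\begin{itemize}
\item a birational map over $k$ to a del Pezzo surface $Z$ of degree at least $5$,
\item a closed point of $Z$ of degree at most $6$, and
\item algebras of the degrees listed in Theorem~\ref{thm.Algebras}, which are all split if and only if $Z(k)\ne\emptyset$.
\end{itemize}
In the second case, splittings of the algebras can be converted into a point of $Z(k)$ in polynomial time. So can a point of $Z(k')$ into a parametrization over $k'$, for any number field $k'\supseteq k$.
\end{lem}
\begin{proof}
Let $T$ and $T'$ be schemes of finite type over a field, and suppose that $T'$ has a point over the residue field of every point of $T$. By Noetherian induction, $T$ is a finite union of locally closed subsets which admit morphisms to $T'$. We call this a \emph{piecewise morphism}. In the same way, parametrizations of a surface over all residue fields of $T$ give a \emph{piecewise family} of parametrizations over $T$.

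The surfaces of degree at most $81$ form a family over a scheme of finite type over $\Q$. By Noetherian induction it suffices to find, in each integral closed subscheme of the base, a dense affine open subset $B$ and algorithms for the inputs $b\in B(k)$. The final algorithm contains the finitely many sets $B$, and the data chosen below, as constants.

Let $\F:=\Q(B)$. If the generic member is not geometrically integral, or not geometrically rational, the same holds for all members after shrinking $B$. (For rationality, spread out a desingularization and use Castelnuovo's criterion.) Then there is nothing to do. Otherwise let $\Sigma$ be a smooth projective model of the generic member. Choose a finite Galois extension $\F'/\F$, with group $G$, over which $\Sigma$ has a parametrization and $\Pic\Sigma_{\overline{\F}}$ is generated by divisors $D_1,\dots,D_l$.

For every subgroup $G'\subseteq G$ choose, over its fixed field, a birational morphism from $\Sigma$ to a Mori surface $\Sigma_{G'}$ as in Theorem~\ref{thm.Isk}. If $K_{\Sigma_{G'}}^2\ge5$, choose also a birational map to a del Pezzo surface $Z$ of degree at least $5$, with the closed point and the algebras of Theorem~\ref{thm.Algebras}. Let $I$ be the affine scheme of splittings of these algebras. By Theorem~\ref{thm.Algebras} there are piecewise morphisms $I\to Z$ and $Z\to I$, and there is a piecewise family of parametrizations of $Z$ over $Z$. Choose them too.

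After shrinking $B$, its normalization $B'$ in $\F'$ is \'etale over it, and all these data extend over $B'$ or $B'/G'$. We may assume that on every fiber the birational maps and their inverses remain mutually inverse, the pieces still cover, the algebras are Azumaya over \'etale centers, and del Pezzo surfaces and conic bundles remain such. The geometric Picard rank $10-K^2$ and all intersection numbers are constant in these families. So the images of the $D_i$ span $\Pic\otimes\,\Q$ of every geometric fiber of $\Sigma_{G'}$, with the same action of $G'$.

Now let $b\in B(k)$. Solving systems of bounded degree, we find a minimal subgroup $G'$ such that $b$ lifts to a point $b'\in(B'/G')(k)$. The Galois group of $k$ acts on the fiber of $B'$ over $b'$ through a subgroup of $G'$. By minimality this subgroup is all of $G'$. So the fiber of $\Sigma_{G'}$ at $b'$ has the same Picard rank as $\Sigma_{G'}$, and it is a Mori surface over $k$. If $K^2\le4$, then $X$ is not rational by Theorem~\ref{thm.Isk}. If $K^2\ge5$, we evaluate the stored formulas at $b'$ and at the given splitting or point. A point of $B'$ over $b$ gives the first assertion of the lemma.
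\end{proof}

\subsection{Without Field Extensions}

\begin{proof}[Proof of Theorem~\ref{thm.Reduction}]
Run Algorithm~\ref{alg.Reduce} and apply Lemma~\ref{lem.Bounded} to its output. The closed point of degree at most $6$ gives the parametrization. A point of $Z(k)$ gives a parametrization over $k$. Conversely, if $X$ is rational then $Z(k)$ is dense in $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.Ground}]
We may assume that Theorem~\ref{thm.Reduction} has produced a map $X\ratto Z$.

(1) We transfer the smooth point $p$ to $Z$ by the argument of Lang and Nishimura. In an affine chart around $p$ let the map be given by polynomials $G_0,\dots,G_e$ of degree at most $d$. By B\'ezout's theorem, those which are non-zero on $X$ have order at most $d\deg X$ at $p$. Expand them up to this order in two local coordinates. Among all monomials that occur, take the least one in the graded lexicographic order. Its coefficients in $G_0,\dots,G_e$ satisfy every homogeneous equation of $Z$. So they are a point of $Z(k)$, and Lemma~\ref{lem.Bounded} gives the parametrization.

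(2)--(4) Factor the centers of the algebras from Lemma~\ref{lem.Bounded}. This gives at most five central simple algebras of degree $2$ or $3$ over number fields. They are all split if and only if $X$ is rational, and splittings yield a parametrization in polynomial time. So (2) and (3) follow from parts (1) and (2) of Theorem~\ref{thm.Split}. In the situation of (4), each algebra is central over $\Q$ or is a quaternion algebra over a quadratic field. So part (3) of that theorem applies.
\end{proof}

\subsection{With Field Extensions}

It remains to find a section of a conic bundle over $\kb$. We use a linear system of equations of the kind in \cite{vHC06}. Its coefficients may generate a field of exponential degree, so we have to solve it without zero tests.

\begin{lem}[A Section by Cramer's Rule]\label{lem.Section}
Let $a_1,a_2,a_3\in k[t]$ be squarefree and pairwise coprime, with degrees not all of the same parity. In polynomial time one can compute a straight line program for a solution $x_1,x_2,x_3\in\kb[t]$ of $\sum a_ix_i^2=0$, and an index $i$ with $x_i\ne0$.
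\end{lem}
\begin{proof}
Put $\alpha_i:=\deg a_i$, $\rho:=\alpha_1+\alpha_2+\alpha_3$ and $n_i:=\lceil(\rho-\alpha_i)/2\rceil$. Exactly two of the numbers $\rho-\alpha_i$ are odd, so $n_1+n_2+n_3=\rho+1$. We look for $x_i$ of degree less than $n_i$. Then $\sum a_ix_i^2$ has degree less than $\rho$.

Let $\tau$ be a root of $a_l$, and let $i,j$ be the other two indices. Choose $s_\tau\ne0$ with $s_\tau^2=-a_j(\tau)/a_i(\tau)$, and consider the linear forms
\[
L_\tau^\pm:=x_i(\tau)\pm s_\tau x_j(\tau).
\]
A choice of one sign for each root gives $\rho$ linear equations in $\rho+1$ unknowns. For any solution, $\sum a_ix_i^2$ has $\rho$ distinct roots and so vanishes. It suffices to choose the signs so that a known maximal minor is non-zero. The signed maximal minors are then a solution with a known non-zero coordinate, and determinants have division-free programs of polynomial length.

Start with the matrix whose row for $\tau$ is either $x_i(\tau)$ or $x_j(\tau)$. Make these choices so that each $x_i$ is used at most $n_i$ times. This is possible by Hall's theorem, since $\alpha_l\le n_i+n_j$ and $\rho\le n_1+n_2+n_3$. One maximal minor is now, up to sign, a product of three Vandermonde determinants. We keep its columns and replace the rows one at a time by $L^+_\tau$ or $L^-_\tau$. We have
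\[
x_i(\tau)=\tfrac12(L_\tau^++L_\tau^-),\qquad x_j(\tau)=\tfrac1{2s_\tau}(L_\tau^+-L_\tau^-).
\]
So for one of the two signs the absolute value of the new minor is at least $\min(1,|s_\tau|)$ times the old one. We approximate both minors numerically and choose a sign which achieves at least half of this.

The $\tau$, their differences and the $s_\tau$ are algebraic numbers of polynomial degree and logarithmic height. Hence there is a polynomially bounded $b$ such that all matrix entries have absolute value at most $2^b$, and the chosen minor stays above $2^{-b}$ during all $\rho$ steps. So polynomially many binary digits suffice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.Closure}]
If $\dim A(6,\mu)=1$, use Algorithm~\ref{alg.Reduce} and the first assertion of Lemma~\ref{lem.Bounded}. Otherwise take $C$ and $q$ from Lemma~\ref{lem.Conic}. After an extension of degree at most two we have $\E=k(t)$. Scaling $q$ and the $x_i$, we make the $a_i$ squarefree and pairwise coprime polynomials.

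If they are constant, one more square root gives a point on $q=0$. If they are not all constant and their degrees have the same parity, adjoin a single root $t_0$ of $a_1a_2a_3$, replace $t$ by $t_0+1/t$, and scale again. The orders of the $a_i$ at $t_0$ did not all have the same parity, so now their degrees do not. Lemma~\ref{lem.Section} therefore gives a solution $(x_1,x_2,x_3)$, say with $x_3\ne0$. Projection from this point gives the parametrization
\[
(t,u)\mapsto(a_1+a_2u^2)\,(x_1,x_2,x_3)-2(a_1x_1+a_2x_2u)\,(1,u,0)
\]
of the conic bundle. We compose it with the birational map to $X$.

For the lower bound let $p_1,\dots,p_d$ be the first $d$ primes, and consider the surface
\[
x^2-ty^2=(t-p_1)\cdots(t-p_d).
\]
It is a conic bundle over the $t$-line, hence geometrically rational. Over a number field $k'$ the point $t=p_i$ is essential unless $p_i$ is a square in $k'$. If the surface is rational over $k'$, then $r\le3$ by the first part of the proof of Lemma~\ref{lem.Minimal}. So $k'$ contains the square roots of $d-3$ distinct primes, and $[k':\Q]\ge2^{d-3}$.
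\end{proof}

\section{Conclusion}\label{sec.Concl}

We have reduced the parametrization of surfaces, in polynomial time, to splitting at most five algebras of degree two or three. In one important situation no such arithmetic is needed. This is the problem of replacing an improper parametrization by a proper one, discussed for instance in \cite[Sect.~4]{Do07}.

\begin{cor}[The L\"uroth Problem in Two Variables]
Let $g_1,\dots,g_l\in k(s,t)$ generate a field $\LL$ of transcendence degree $2$ over $k$. In deterministic polynomial time one can decide whether $\LL$ is purely transcendental over $k$, and if so compute $u,v\in k(s,t)$ with $\LL=k(u,v)$.
\end{cor}
\begin{proof}
Choose algebraically independent $x,y$ among the $g_i$, and a primitive element $z=\sum c^ig_i$ as in Lemma~\ref{lem.Noether}. Their irreducible relation $f$ defines a geometrically integral surface $X$. Find small integers $s_0,t_0$ at which $x,y,z$ are defined and $(\partial f/\partial z)(x,y,z)$ does not vanish. They give a smooth point in $X(k)$. Apply Theorem~\ref{thm.Ground}(1), and take for $u,v$ the coordinates of the inverse of the parametrization.
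\end{proof}

One problem remains open. Can a rational point on a del Pezzo surface of degree $6$ over $\Q$ be found in polynomial time with an oracle for factoring integers? A positive answer would remove the exception in Theorem~\ref{thm.Ground}(4). By Remark~\ref{rem.Hard} it would also solve norm equations for all cubic fields, and we do not know how to do this.

\appendix
\section{Some Facts on Surfaces and Algebras}

All fields in this appendix have characteristic zero.

\begin{thm}[Rational Singularities]\label{thm.RatSing}
Let $Y$ and $Y'$ be normal surfaces.
\begin{enumerate}
\item If $Y'\to Y$ is finite and onto and $Y'$ has rational singularities, then so has $Y$. In particular quotient singularities are rational.
\item If $Y'\to Y$ is proper and birational and $Y$ has rational singularities, then so has $Y'$.
\item If $Y$ has rational singularities and $\pi:S\to Y$ is a desingularization, then $\pi_*\omega_S=\omega_Y$ and $R^1\pi_*\omega_S=0$, and every $\pi$-nef line bundle is $\pi$-generated.
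\end{enumerate}
\end{thm}
\begin{proof}
See \cite[Sect.~5.1]{KM98} and \cite[Prop.~1.2, Thm.~12.1]{Li69}.
\end{proof}

\begin{thm}[Stable Pointed Rational Curves]\label{thm.Stable}
Let $B$ be a smooth curve. A projective line with at least three distinct marked rational points over the function field of $B$ extends to a family $\cC\to B$ of stable pointed curves. Let $\omega$ be the relative dualizing sheaf twisted by the marked sections. It is relatively ample and relatively generated. Taking residues identifies its direct image with the trivial bundle of tuples with sum zero.
\end{thm}
\begin{proof}
See \cite{Kn83,Ka93}.
\end{proof}

Call a smooth projective geometrically rational surface over a field $\F$ a \emph{Mori surface} if it is a del Pezzo surface of Picard rank $1$, or a conic bundle of Picard rank $2$ over a curve of genus zero. Picard ranks are taken over $\F$.

\begin{thm}[Manin, Iskovskikh]\label{thm.Isk}
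Every smooth projective geometrically rational surface over $\F$ has a birational morphism to a Mori surface. A Mori surface with $K^2\le4$ is not rational over $\F$. A Mori surface with $K^2\ge5$ is birational over $\F$ to a del Pezzo surface of degree at least $5$.
\end{thm}
\begin{proof}
See \cite{Is79} and \cite[Sect.~4]{Is96}, where the rationality criterion is stated for minimal surfaces. A conic bundle of rank $2$ with $K^2\le4$ is minimal unless $K^2=3$, and then it is the blow up of a minimal quartic del Pezzo surface. For $K^2=5,6$ it is a del Pezzo surface, and $K^2=7$ does not occur. For $K^2=8$ it is a form of $\P^1\times\P^1$, or it has a section and is birational to the product of its base with $\P^1$.
\end{proof}

A \emph{splitting} of an Azumaya algebra is an isomorphism with a matrix algebra over its center.

\begin{thm}[Del Pezzo Surfaces of Large Degree]\label{thm.Algebras}
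Let $Z$ be a del Pezzo surface of degree at least $5$ over $\F$. It has a closed point of degree at most $6$. It is rational over every extension field over which it has a point. Moreover there are Azumaya algebras, as follows, such that $Z$ has a point over an extension $\F'$ if and only if all of them split after tensoring with $\F'$:
\begin{itemize}
\item in degree $9$, an algebra of degree $3$ over $\F$;
\item for a form of $\P^1\times\P^1$, a quaternion algebra over a quadratic \'etale algebra;
\item in degree $6$, an algebra of degree $3$ over a quadratic \'etale algebra, and a quaternion algebra over a cubic \'etale algebra;
\item none in the remaining cases.
\end{itemize}
\end{thm}
\begin{proof}
For rationality and the remaining cases see \cite[Chp.~IV]{Ma86} and \cite{SD72}. In degree $9$ the surface is a Severi--Brauer surface and has a point of degree at most $3$. A form of $\P^1\times\P^1$ is the Weil restriction of a conic and has a point of degree at most $4$. In degree $6$ a linear section gives the point, and the algebras are those of \cite{Bl10}. See also \cite{AB18}.
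\end{proof}

\begin{thm}[Splitting Algebras]\label{thm.Split}
Let $A$ be a central simple algebra of degree $2$ or $3$ over a number field $L$, given by $L$ and by structure constants.
\begin{enumerate}
\item Whether $A$ is split is in $\mathrm{NP}\cap\mathrm{coNP}$. It can be decided in Las Vegas polynomial time with an oracle for factoring integers.
\item If $A$ is split, it has a splitting of polynomial size. Under GRH one can be found in quantum polynomial time.
\item If $A$ is split, and either $L=\Q$ or $A$ is a quaternion algebra over a quadratic field, then a splitting can be found in Las Vegas polynomial time with an oracle for factoring integers.
\end{enumerate}
\end{thm}
\begin{proof}
For (1) see \cite{Ro92,IR93}. By \cite{IRS12} a split algebra has a zero divisor of polynomial size. In degree at most $3$ it has rank one or corank one, so it yields a minimal left ideal and hence a splitting. The quantum algorithm is in \cite{KuM23}. For (3) see \cite{IRS12,Ku19}.
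\end{proof}

\end{document}
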